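# Global well-posedness of the periodic KP-II equation in $H^{s,0}(\mathbb T^2)$ for $s>-1/4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that KP-II on $\mathbb T^2$ is globally well-posed in $H^{s,0}$ for $-1/4<s<0$, with a real-analytic flow and bounds uniform in time. The best previous result was local well-posedness for $s>-1/90$, with a continuous flow. Our range is optimal for an analytic flow, except possibly for the endpoint.

## 1. Introduction

We study real solutions of
$$u_t+u_{xxx}+\partial_x^{-1}u_{yy}=\partial_x(u^2),\qquad u(0)=f,\tag{1}$$
on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ with normalized measure. As usual, data have zero mean in $x$, so their spectrum lies in $\Gamma=\{\zeta=(k,\eta)\in\mathbb Z^2:k\ne0\}$. Set $\|f\|_{H^{s,0}}=\||k|^s\hat f\|_{\ell^2(\Gamma)}$.

**Previous results.** Bourgain [B] proved global well-posedness in $L^2(\mathbb T^2)$. Herr, Schippa and Tzvetkov [HST] proved local well-posedness in $H^{s,0}$ for $s>-1/90$. This is the best result I know of; see also the 2026 account in [C]. Adapting an argument of Grünrock, they also showed that the flow is not $C^3$ for $s<-1/4$. They left open the regularity of the flow for negative $s$, and whether low regularity methods based on integrability extend to two-dimensional models. I know of no earlier global well-posedness result below $L^2(\mathbb T^2)$.

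**Theorem.** *Let $-1/4<s<0$.*

*(a) For every $T>0$, the solution map of (1) on smooth real data extends uniquely to a continuous map $H^{s,0}\to C([-T,T];H^{s,0})$. The extension is real-analytic, and Lipschitz on bounded sets.*

*(b) The resulting global solutions satisfy*
$$\sup_{t\in\mathbb R}\|u(t)\|_{H^{s,0}}\le C_s\|f\|_{H^{s,0}}\big(1+\|f\|_{H^{s,0}}\big)^{4|s|}.$$

As in [HST], solutions are the unique limits of smooth solutions. We make no claim about $s=-1/4$ or about unconditional uniqueness.

**Method.** We start from the idea of Kato's work on the periodic Kawahara equation [K], which builds on Bejenaru–Tao [BT]. One weakens the Bourgain norm enough to accommodate the high-modulation part of the quadratic iterate, and keeps control of $C_tH^s$ through a separate $\ell^2L^1_\tau$ norm. Here we give up slightly more than $1/8$ of a derivative in the $X^{s,1/2}$ norm, and keep both an $\ell^2L^1_\tau$ norm and an $L^4$ norm at full strength. We combine this space with a normal form, in the spirit of [S, BIT], and a cancellation in the resulting cubic term.

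For the global bound we use a modified mass with correction terms, as in the I-method part of [K]. We obtain all the corrections at once from a Floquet eigenvalue of the Lax operator. This step is inspired by the one-dimensional conservation laws of [KVZ, KT]. The Floquet theory of this operator goes back to Krichever [Kr].

**Quoted results.** Let $\omega(\zeta)=k^3-\eta^2/k$, and let $S(t)$ have symbol $e^{it\omega}$. Write $\tilde u$ for the space-time Fourier transform, $\mu=\tau-\omega(\zeta)$, and $\|u\|_{X^{s,b}}=\||k|^s\langle\mu\rangle^b\tilde u\|_{\ell^2L^2}$. We use the following.

* **(Q1)** [B] Smooth real data have global smooth solutions. These conserve the $L^2$ norm and depend continuously on the data in $C^\infty$.
* **(Q2)** [HST, Section 3] If $\hat f$ is supported in $\{|k|\sim N,\ |\eta|\lesssim N^2\}$, then $\|S(t)f\|_{L^4([0,1]\times\mathbb T^2)}\lesssim_\varepsilon N^{1/8+\varepsilon}\|f\|_2$.
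* **(Q3)** [BD, Theorem 1.2] Partition a truncated cone in $\mathbb R^3$ into sectors of aperture $\beta$. If $\hat F_j$ is supported in the $O(\beta^2)$-neighbourhood of the $j$th sector, then $\|\sum F_j\|_4\lesssim_\varepsilon\beta^{-\varepsilon}(\sum\|F_j\|_4^2)^{1/2}$.
* **(Q4)** (See [GTV].) $L^4$ estimates for free solutions transfer to $X^{0,1/2+\varepsilon}$. For $\psi\in C_c^\infty(\mathbb R)$ and $T\le1$, we have $\|\psi S(t)f\|_{X^{s,1/2+\varepsilon}}\lesssim\|f\|_{H^{s,0}}$ and
$$\Big\|\psi(t/T)\int_0^tS(t-t')F\,dt'\Big\|_{X^{s,1/2+\varepsilon}}\lesssim T^\varepsilon\|F\|_{X^{s,-1/2+2\varepsilon}}.$$

Throughout,
$$\sigma=-s,\qquad \delta=\tfrac12(\tfrac14-\sigma),\qquad a=\sigma+\tfrac18=\tfrac38-2\delta,$$
and $\varepsilon>0$ is fixed and small compared with $\delta$. Implicit constants may depend on $\sigma$ and $\varepsilon$. In exponents $C\varepsilon$, the constant $C$ is absolute. Dyadic numbers are at least $1$.

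## 2. The modified Bourgain space

Call $v(\zeta)=\eta/k$ the *slope* of $\zeta$. Let $P_N$ project to $N\le|k|<2N$. For an interval $I$, let $P_I$ project to $v\in I$. For dyadic $R$ put $\mathcal I_R=\{[jR,(j+1)R):j\in\mathbb Z\}$. Let $u^\sharp$ have Fourier transform $|\tilde u|$. Define
$$\|u\|_{Y^s}=\||k|^s\tilde u\|_{\ell^2_\zeta L^1_\tau},\qquad [u]_R=\Big(\sum_{I\in\mathcal I_R}\|P_Iu^\sharp\|_{L^4(\mathbb R\times\mathbb T^2)}^2\Big)^{1/2},$$
$$\|u\|_Z=\|u\|_{X^{-a-\delta,1/2}}+\|u\|_{Y^{-\sigma}}+\sup_{N\le R}N^{-a}R^{-\varepsilon}[P_Nu]_R.$$
Since $\|u^\sharp\|_4^2$ is a constant multiple of $\||\tilde u|*|\tilde u|\|_2$, all these norms are monotone in $|\tilde u|$. In multilinear estimates we may therefore take Fourier transforms to be nonnegative and bound symbols pointwise. The Banach space $Z$ embeds in $C_b(\mathbb R;H^{s,0})$.

**Lemma 1.** *For dyadic $N\le R$,*
$$[P_Nu]_R\lesssim N^{1/8}R^\varepsilon\|P_Nu\|_{X^{0,1/2+\varepsilon}}.$$
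*In particular, $X^{s,1/2+\varepsilon}\subset Z$.*

*Proof.* By (Q4) and orthogonality, it suffices to show for $I\in\mathcal I_R$ that
$$\|S(t)P_NP_If\|_{L^4([0,1]\times\mathbb T^2)}\lesssim N^{1/8}R^\varepsilon\|f\|_2.$$
For $j\in\mathbb Z$ we have $\omega(k,\eta+jk)=\omega(k,\eta)-2j\eta-j^2k$. So an integer shift of all slopes corresponds to a measure-preserving change of $(x,y)$ at each time. The case $R=N$ thus follows from (Q2).

In general we may assume $I=[0,R)$ and $k>0$. Multiply the solution by a Schwartz function of $t$ that has compact Fourier support and is bounded below on $[0,1]$. The product has spectrum in $\tau=-\eta^2/k+O(N^3)$. In the variables $(k,\eta,\tau)=(Nk',NR\eta',-NR^2\tau')$, this lies within $O(N^2/R^2)$ of a fixed truncated piece of the cone $k'\tau'=\eta'^2$. Intervals of $\mathcal I_N$ become sectors of aperture $\sim N/R$.

Inequality (Q3) passes to periodic functions: multiply by $\phi(x/\lambda,y/\lambda)$ with $\hat\phi\in C_c^\infty$, and let $\lambda\to\infty$. Together with the case $R=N$, it gives the constant $(R/N)^\varepsilon N^{1/8+\varepsilon}$. ∎

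For $\zeta_1,\zeta_2,\zeta_1+\zeta_2\in\Gamma$, define
$$\theta(\zeta_1,\zeta_2)=\frac{v_1-v_2}{k_1+k_2},\qquad q(\zeta_1,\zeta_2)=k_1k_2(3+\theta^2).$$
Direct calculation gives
$$\Omega(\zeta_1,\zeta_2):=\omega(\zeta_1+\zeta_2)-\omega(\zeta_1)-\omega(\zeta_2)=(k_1+k_2)q,\tag{2}$$
$$v(\zeta_1+\zeta_2)=v_1-k_2\theta=v_2+k_1\theta.\tag{3}$$

A *block* $(N_1,N_2,n,\Theta)$ is the set of pairs for which $|k_1|$, $|k_2|$, $|k_1+k_2|$ and $1+|\theta|$ have these dyadic sizes. Let $\Pi(f,g)$ be the product $fg$ with its frequency sum restricted to the block. Put
$$N=\max(N_1,N_2,n),\quad R=N\Theta,\quad Q=N_1N_2\Theta^2,\quad \Delta=\min(N_1,N_2,n)R^{1/2}.$$
On a nonempty block the three slopes differ by $O(R)$, and
$$|q|\sim Q,\qquad R\lesssim Q\le R^2,\qquad \Delta/Q\sim nN^{-3/2}\Theta^{-3/2}.\tag{4}$$
There are $O((1+\log Q)^3)$ nonempty blocks with a given $Q$.

**Lemma 2.** *Let $f=P_{N_1}f$ and $g=P_{N_2}g$ have nonnegative Fourier transforms.*

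1. *On $\mathbb T^2$, $\|\Pi(f,g)\|_2\lesssim\Delta\|f\|_2\|g\|_2$. Hence, in space-time, $\Pi$ has norm $O(\Delta)$ from $L^2\times Y^0$ and $Y^0\times L^2$ to $L^2$, and from $Y^0\times Y^0$ to $Y^0$.*
2. *In space-time, $\|\Pi(f,g)\|_2\lesssim[f]_R[g]_R$.*
3. *If $N_1\le N_2$, then $\sum_{I\in\mathcal I_R}\|P_I\Pi(f,g)\|_4\lesssim\Delta\|f\|_{Y^0}[g]_R$.*

*Proof.* There are $O(\Delta^2)$ frequencies with $|k|\sim\min(N_1,N_2,n)$ and slope in a given interval of length $O(R)$. So once another frequency of the triple is fixed, the one with smallest $|k|$ has $O(\Delta^2)$ possible values. Duality and Cauchy–Schwarz give part 1.

Let $I^*$ be a fixed large dilate of $I$. On the Fourier side, $\Pi(f,g)$ is dominated by $\sum_{I\in\mathcal I_R}P_If\cdot P_{I^*}g$. Hölder and Cauchy–Schwarz give part 2.

Similarly, $P_I\Pi(f,g)$ is dominated by $P_nP_I(P_{I^*}f\cdot P_{I^*}g)$. If $N_1\le n$, the count above gives $\|P_{I^*}f\|_\infty\lesssim\Delta\|P_{I^*}f\|_{Y^0}$. If $n<N_1$, the count and two applications of Hausdorff–Young show that $P_nP_I:L^{4/3}(\mathbb T^2)\to L^4(\mathbb T^2)$ has norm $O(\Delta)$. In both cases
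$$\|P_I\Pi(f,g)\|_4\lesssim\Delta\|P_{I^*}f\|_{Y^0}\|P_{I^*}g\|_4.$$
Cauchy–Schwarz in $I$ gives part 3. ∎

## 3. Local well-posedness

### 3.1 The normal form

For $\Lambda\ge1$, let $B$ and $\mathcal R$ be the bilinear operators with symbols
$$q^{-1}\mathbf 1_{|\Omega|>\Lambda}\qquad\text{and}\qquad i(k_1+k_2)\mathbf 1_{|\Omega|\le\Lambda},$$
with inputs and output restricted to $\Gamma$. By (2), smooth solutions satisfy
$$(\partial_t+\partial_x^3+\partial_x^{-1}\partial_y^2)\big(u+B(u,u)\big)=\mathcal R(u,u)+2B(u,\partial_x(u^2)).\tag{5}$$

**Lemma 3.** *We have*
$$\|B(u_1,u_2)\|_Z\lesssim\Lambda^{-\delta/4}\|u_1\|_Z\|u_2\|_Z,\qquad \|\mathcal R(u_1,u_2)\|_{X^{s,0}}\lesssim_\Lambda\|u_1\|_Z\|u_2\|_Z.$$
*The first estimate also holds with $H^{s,0}$ in place of $Z$.*

*Proof.* Normalize $\|u_i\|_Z=1$ and consider $Q^{-1}\Pi(u_1,u_2)$ on one block.

By Lemma 2(1) and (4), its $Y^{-\sigma}$ norm is
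$$\lesssim n^{-\sigma}(\Delta/Q)N^{2\sigma}\lesssim N^{\sigma-1/2}\Theta^{-3/2}.$$
The same calculation applies in $H^{s,0}$.

For the $L^4$ component, each $I\in\mathcal I_R$ meets at most $R/n$ intervals of $\mathcal I_{R'}$ when $R'\ge n$. By Lemma 2(3), this component is
$$\lesssim n^{-a}(R/n)^{1/2}(\Delta/Q)N^{\sigma+a}R^\varepsilon\lesssim N^{\sigma-1/2}\Theta^{-1}R^\varepsilon.$$

For the $X^{-a-\delta,1/2}$ norm, use $\langle\mu\rangle\lesssim\langle\mu_1\rangle+\langle\mu_2\rangle+nQ$. By Lemma 2(1), the first two terms contribute
$$\lesssim n^{-a-\delta}(\Delta/Q)N^{a+\delta+\sigma}\lesssim N^{\sigma-1/2}\Theta^{-3/2}.$$
By Lemma 2(2) and $n\lesssim Q$, the last contributes
$$\lesssim n^{1/2-a-\delta}Q^{-1/2}(N_1N_2)^aR^{2\varepsilon}\lesssim Q^{-\delta+2\varepsilon}.$$

Since $N^{\sigma-1/2}\Theta^{-1}\le R^{-1/4}\le Q^{-1/8}$, every contribution is $O(Q^{-\delta+2\varepsilon})$. Since $|\Omega|\sim nQ\lesssim Q^2$, only blocks with $Q\gtrsim\Lambda^{1/2}$ occur in $B$. Summing proves the bounds for $B$. Only finitely many blocks occur in $\mathcal R$, so Lemma 2(2) gives its bound. ∎

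### 3.2 A cancellation

Let $\zeta_0,\dots,\zeta_3\in\Gamma$ have sum zero. For $\{j,j',j''\}=\{1,2,3\}$ and $k_0+k_j\ne0$, put
$$q_j=q(\zeta_0,\zeta_j),\qquad q_j'=q(\zeta_{j'},\zeta_{j''}),\qquad m_j=\frac{k_0}{q_j}\mathbf 1_{|\Omega(\zeta_0,\zeta_j)|>\Lambda},$$
$$m_j^{\rm r}=\frac{|k_0|}{k_0^2+|q_j|+|q_j'|},\qquad m_j^{\rm nr}=\frac{|k_0|}{|q_j|}\,\frac{|q_j-q_j'|}{|q_j|+|q_j'|}.$$
If $k_0+k_j=0$, set $m_j=m_j^{\rm r}=m_j^{\rm nr}=0$.

As $\omega$ is odd, $\Omega(\zeta_1,\zeta_2+\zeta_3)=\Omega(\zeta_0,\zeta_1)$. Hence $(k_2+k_3)/q(\zeta_1,\zeta_2+\zeta_3)=k_0/q_1$. After symmetrization, the cubic term in (5) is therefore $\mathcal C(u,u,u)$, where $\mathcal C$ has symbol $\frac{2i}3(m_1+m_2+m_3)$ and output frequency $-\zeta_0$. Also, by (2),
$$\sum_{i=0}^3\omega(\zeta_i)=-(k_0+k_j)(q_j-q_j').\tag{6}$$

**Lemma 4.** $|m_1+m_2+m_3|\lesssim_\Lambda\sum_{j=1}^3(m_j^{\rm r}+m_j^{\rm nr})$.

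*Proof.* Fix a small absolute constant $c$. Call $j$ *bad* if $k_0+k_j\neq0$ and
$$|q_j-q_j'|\le c|q_j|,\qquad |q_j|\le ck_0^2,\qquad |k_0|>\Lambda.$$
If the first inequality fails, then $|m_j|\lesssim m_j^{\rm nr}$. If it holds but another fails, then $|m_j|\lesssim_\Lambda m_j^{\rm r}$. So we may assume that $1$ is bad and $|k_2|\le|k_3|$.

Put $\gamma=|q_1|/k_0^2\le c$. We have $3|k_0k_1|\le\gamma k_0^2$ and $3|k_2k_3|\le2\gamma k_0^2$. As the $k_i$ sum to zero,
$$|k_1|+|k_2|\lesssim\gamma|k_0|,\qquad k_3=-k_0(1+O(\gamma)).$$
Thus $3$ is not bad, and the cutoffs in $m_1$ and $m_2$ equal $1$.

The frequencies $\zeta_0+\zeta_1$ and $\zeta_2+\zeta_3$ have the same slope. By (3) and $|\theta|\le3+\theta^2$,
$$|v_0-v_3|\le\frac{|q_1|}{|k_0|}+\frac{|q_1'|}{|k_3|}\lesssim\gamma|k_0|.$$
It follows that $\theta(\zeta_0,\zeta_2)=-(1+O(\gamma))\theta(\zeta_3,\zeta_2)+O(\gamma)$, and hence $q_2=-q_1'(1+O(\gamma))$. In particular $|q_2|\sim|q_1|$, and
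$$|m_1+m_2|=\frac{|k_0||q_1+q_2|}{|q_1q_2|}\lesssim\frac{|k_0||q_1-q_1'|}{q_1^2}+\frac1{|k_0|}\lesssim m_1^{\rm nr}+m_1^{\rm r}.\qquad∎$$

### 3.3 The trilinear estimate

**Proposition 5.** $\|\mathcal C(u_1,u_2,u_3)\|_{X^{s,-1/2+2\varepsilon}}\lesssim_\Lambda\prod_{i=1}^3\|u_i\|_Z$.

*Proof.* Normalize $\|u_i\|_Z=1$ and test against $u_0$ with $\|u_0\|_{X^{\sigma,1/2-2\varepsilon}}=1$. Take all Fourier transforms nonnegative. By Lemma 4 and symmetry, it suffices to bound the quadrilinear form with symbol $m_1^{\rm r}+m_1^{\rm nr}$.

Restrict $(\zeta_0,\zeta_1)$ to a block $(N_0,N_1,n,\Theta)$, with associated $\Pi,N,R,Q,\Delta$. Restrict $(\zeta_2,\zeta_3)$ to a block $(N_2,N_3,n,\Theta')$, with associated $\Pi',Q'$. Put
$$M=\max(Q,Q'),\qquad L=nM.$$
All block parameters and all differences of slopes are $O(M)$. In this proof, $\lessapprox$ allows a factor $M^{C\varepsilon}$. We show that each such piece is $\lessapprox M^{-\delta}$, which is summable over pairs of blocks.

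Let $\ell_i=\min(1,|\mu_i|/L)$. By (6), $|\sum_i\mu_i|\sim n|q_1-q_1'|$. Therefore
$$m_1^{\rm r}+m_1^{\rm nr}\lesssim\frac{N_0}{N_0^2+M}\mathbf 1_{|\mu_0|\le L}+\frac{N_0}Q\Big(\ell_0+\mathbf 1_{|\mu_0|\le L}(\ell_1+\ell_2+\ell_3)\Big).\tag{7}$$
Replace $u_i$ by $P_{N_i}u_i$. Let $u_i^L$ have transform $\ell_i\tilde u_i$, and let $u_0'$ have transform $\mathbf 1_{|\mu|\le L}\tilde u_0$. For $i=1,2,3$ and $N_i\le R'\lesssim M$, the definition of $Z$ gives
$$\|u_i\|_{Y^0}\lesssim N_i^\sigma,\qquad[u_i]_{R'}\lessapprox N_i^a,\qquad\|u_i^L\|_2\lesssim M^\delta N_i^aL^{-1/2}.$$
For $N_0\le R'\lesssim M$, Lemma 1 and $L\lesssim M^2$ give
$$\|u_0'\|_{Y^0}\lessapprox N_0^{-\sigma},\qquad[u_0']_{R'}\lessapprox N_0^{a-2\sigma},\qquad\|u_0^L\|_2\lessapprox N_0^{-\sigma}L^{-1/2}.$$
By Lemma 2(2), $\|\Pi'(u_2,u_3)\|_2\lessapprox M^a$ and $\|\Pi(u_0',u_1)\|_2\lessapprox N_0^{-2\sigma}M^a$. So the first term of (7) contributes
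$$\lessapprox\frac{N_0^{1-2\sigma}M^{2a}}{N_0^2+M}\le M^{2a-\sigma-1/2}=M^{-2\delta}.$$

We claim that each of the other four terms, without its coefficient $N_0/Q$, is
$$\lessapprox\Delta N_0^{-\sigma}N_1^\sigma N^{1/8}M^{a+\delta}L^{-1/2}.\tag{8}$$
For $\ell_0$ and $\ell_1$, Lemma 2(1) gives
$$\|\Pi(u_0^L,u_1)\|_2+\|\Pi(u_0',u_1^L)\|_2\lessapprox\Delta N_0^{-\sigma}N_1^aM^\delta L^{-1/2}.$$
Pairing with $\Pi'(u_2,u_3)$ gives (8).

For $\ell_2$, apply Lemma 2(3) with the lower-frequency factor in $Y^0$:
$$\sum_{I\in\mathcal I_R}\|P_I\Pi(u_0',u_1)\|_4\lessapprox\Delta N_0^{-\sigma}N_1^\sigma N^{1/8}.$$
For fixed $I$, the slope $v_3$ lies in an interval of length $O(M)$. The corresponding part of $u_3$ has $L^4$ norm $\lessapprox N_3^a$. Hölder's inequality with $u_2^L\in L^2$, and $N_2N_3\le M$, give (8). The term $\ell_3$ is symmetric.

Finally, by (4), the product of (8) and $N_0/Q$ is
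$$\lesssim N_0^{1-\sigma}N_1^\sigma n^{1/2}N^{-3/2}\,N^{1/8}M^{a+\delta-1/2}\lesssim M^{a+\delta-3/8}=M^{-\delta}.\qquad∎$$

### 3.4 The contraction

**Proposition 6.** *For every $r>0$ there is $T=T(r)>0$ such that the smooth flow extends to a Lipschitz, real-analytic map from the real ball $\{\|f\|_{H^{s,0}}<r\}$ to $C([-T,T];H^{s,0})$.*

*Proof.* Let $Z_T$ be the space of restrictions of $Z$ to $[-T,T]$, with the quotient norm. The forms estimated above converge absolutely. So $B,\mathcal R,\mathcal C$ are distributional limits of their truncations to finitely many spatial frequencies. They thus act locally in time, and their estimates pass to $Z_T$. For complex $f$ of norm less than $r$, consider
$$\mathcal T_f(u)=S(t)\big(f+B(f,f)\big)-B(u,u)+\int_0^tS(t-t')\big(\mathcal R(u,u)+\mathcal C(u,u,u)\big)\,dt'.$$
For large $\Lambda$, the first term has norm at most $C_1r$. The operator $B$ has norm $O(\Lambda^{-\delta/4})$. By (Q4), Lemmas 1 and 3, and Proposition 5, the two multilinear Duhamel operators have norm $O_\Lambda(T^\varepsilon)$.

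Choose $\Lambda$ large and then $T$ small. Then $\mathcal T_f$ maps the ball of radius $3C_1r$ into the ball of radius $2C_1r$, with Lipschitz constant at most $1/2$. Its fixed point is Lipschitz in $f$. It is also holomorphic in $f$, being a uniform limit of polynomial iterates.

Let $f$ be smooth and real, and let $u_\lambda$ be the smooth solution with datum $\lambda f$, $0\le\lambda\le1$. By (5), $u_\lambda=\mathcal T_{\lambda f}(u_\lambda)$. By (Q1), $\|u_\lambda\|_{Z_T}$ is continuous in $\lambda$. It vanishes at $\lambda=0$ and cannot take values in $(2C_1r,3C_1r]$. Thus $u_1$ lies in the ball and equals the fixed point. Density of smooth data completes the proof. ∎

## 4. A conserved Floquet eigenvalue

Put $U=-u/3$ and $\partial_*=3^{-1/2}\partial_y$. Equation (1) becomes
$$U_t+U_{xxx}+6UU_x+3\partial_x^{-1}\partial_*^2U=0.$$
Its left side is the commutator of the classical Lax pair [D],
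$$\big[\partial_*-\partial_x^2-U,\ \ \partial_t+4\partial_x^3+6U\partial_x+3U_x+3(\partial_x^{-1}\partial_*U)\big].$$
Let $\xi\in\mathbb R$, and let $\kappa\in\mathbb Z+\frac12$ with $\kappa>4$. Set
$$D=\partial_*-\partial_x^2-(\xi+i\kappa)\partial_x.$$
Conjugating by $e^{(\xi+i\kappa)x/2}$ shows that, along a smooth solution, $D-U$ commutes with $\partial_t+\mathcal M$. Here $\mathcal M$ is a differential operator in $x$ with smooth periodic coefficients.

The symbol of $D$ on $\mathbb Z^2$ is
$$p(\zeta)=k(k+\kappa)+i(\eta/\sqrt3-k\xi),$$
so $|p(\zeta)|\ge\frac12$ for $\zeta\neq0$. On $\Gamma$ write
$$p=kg,\qquad g=k+\kappa+i(\nu-\xi),\qquad \nu=v/\sqrt3.$$
Define $|U|_\kappa=\|(\kappa+|k|)^{-\sigma}\hat U\|_{\ell^2}$ and
$$w_2=\sum_{\zeta\in\Gamma}\frac{\hat U(\zeta)\hat U(-\zeta)}{p(\zeta)},\qquad w_3=\sum_{\substack{\zeta_1+\zeta_2+\zeta_3=0\\ \zeta_j\in\Gamma}}\frac{\hat U(\zeta_1)\hat U(\zeta_2)\hat U(\zeta_3)}{p(\zeta_1)p(-\zeta_3)}.$$

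**Proposition 7.** *There is $c_0>0$ with the following property. To each smooth $U$ with spectrum in $\Gamma$ and $|U|_\kappa\le c_0\kappa^{1/4}$ one can assign numbers $w(\xi,\kappa;U)$, $\xi\in\mathbb R$, such that*
$$\int_{\mathbb R}|w-w_2-w_3|\,d\xi\lesssim\kappa^{-1-4\delta}|U|_\kappa^4.\tag{9}$$
*Along a smooth solution, $w$ is constant on any time interval on which the hypothesis holds.*

*Proof.* We work with complex $U$ in the larger ball $|U|_\kappa\le2c_0\kappa^{1/4+\delta}$. There
$$\mathfrak m:=\kappa^{\sigma-1/2}|U|_\kappa\le2c_0\kappa^{-\delta}.$$
In this proof, $\lessapprox$ allows a factor $\kappa^{C\varepsilon}$. Let $\rho=1+|p|$. Let $E$ and $E'$ be the spaces on $\mathbb T^2$ with norms $\|\rho^{1/2}\hat F\|_{\ell^2(\mathbb Z^2)}$ and $\|\rho^{-1/2}\hat F\|_{\ell^2(\mathbb Z^2)}$. Write $\langle F\rangle$ for the mean over $\mathbb T^2$, and $PF=F-\langle F\rangle$.

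**Step 1: removing low frequencies.** Split $U=U_l+U_h$, where $U_l$ contains the frequencies $|k|\le\kappa/2$. Set $\Phi=D^{-1}U_l$ and $h=\Phi_x$, so $\hat h=i\hat U_l/g$. Then
$$e^{-\Phi}(D-U)e^\Phi=D-V,\qquad V=U_h+h^2+2h\partial_x.$$
For $0<|k|\le\kappa/2$ and $r>1$,
$$|g|\sim\kappa+|\nu-\xi|,\qquad\sum_\eta|g|^{-r}\lesssim_r\kappa^{2-r}.\tag{10}$$

**Step 2: $V$ is small.** By the Hilbert–Schmidt bound, multiplication by $F$ satisfies
$$\|F\|_{E\to E'}^2\le\sum_\zeta|\hat F(\zeta)|^2J(\zeta),\qquad J(\zeta)=\sum_{\zeta'\in\mathbb Z^2}\frac1{\rho(\zeta')\rho(\zeta+\zeta')}.$$
Cauchy–Schwarz gives $J\le\sum\rho^{-2}\lesssim1$. We claim that for $k\ne0$,
$$J(\zeta)\lesssim(\kappa+|k|)^{4\varepsilon-1}(1+|\nu-\xi|)^{-\varepsilon}.\tag{11}$$

Let $\rho_+\ge\rho_-$ be the two factors in the denominator, and put $d_j=1+|j(j+\kappa)|$. Since $\operatorname{Im}p$ is additive, $\rho_+\gtrsim d_{k'}+d_{k+k'}+|\nu-\xi|$. Also $(\rho_+\rho_-)^{-1}\le\rho_+^{\varepsilon-1}\rho_-^{-1-\varepsilon}$ and $\sum_{\eta'}\rho_-^{-1-\varepsilon}\lesssim1$. Hence
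$$J(\zeta)\lesssim(1+|\nu-\xi|)^{-\varepsilon}\sum_{k'}(d_{k'}+d_{k+k'})^{2\varepsilon-1}.$$
As $k\neq0$, the last sum is at most $2\sum_{j\ne0}d_j^{2\varepsilon-1}\lesssim\kappa^{4\varepsilon-1}$. If $|k|\ge4\kappa$, then $d_{k'}+d_{k+k'}\gtrsim k^2+k'^2$, so the sum is $O(|k|^{4\varepsilon-1})$. This proves (11).

Define
$$b(\xi)^2=\sum_{\zeta\in\Gamma}(\kappa+|k|)^{4\varepsilon-1}(1+|\nu-\xi|)^{-\varepsilon}|\hat U(\zeta)|^2.$$
Then $\|U_h\|_{E\to E'}\lesssim b$, and Minkowski's inequality gives $\|b\|_{L^\infty}+\|b\|_{L^{4/\varepsilon}}\lessapprox\mathfrak m$. From $|g|^{-1}\lesssim|g|^{\varepsilon/2-1}(1+|\nu-\xi|)^{-\varepsilon/2}$ and (10), we obtain
$$\|\hat h\|_{\ell^2}\lessapprox\kappa^{-1/2}b,\qquad\|\hat h\|_{\ell^2_k\ell^1_\eta}\lessapprox\kappa^{1/2}b,\qquad\|\hat h\|_{\ell^1}\lessapprox\kappa b.$$

Young's inequality now gives $\|\widehat{h^2}\|_{\ell^\infty_k\ell^2_\eta}\lessapprox b^2$. Since $\sum_{|k|\le\kappa}\sup_\eta J\lessapprox1$, we get $\|h^2\|_{E\to E'}\lessapprox b^2$.

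On input frequencies $|k'|\le4\kappa$, (11) shows that $h\partial_x$ has norm $\lessapprox\kappa\cdot\kappa^{-1/2}\|h\|_2\lessapprox b$. On inputs with $|k'|>4\kappa$, we have $\rho\gtrsim k'^2$ at the input and $\rho\gtrsim\kappa^2$ at the output. The norm there is $\lesssim\kappa^{-1}\|h\|_\infty\lessapprox b$. Altogether,
$$\|V\|_{E\to E'}\le A(\xi):=C'\kappa^{C\varepsilon}(b+b^2),\qquad\|A\|_{L^\infty}+\|A\|_{L^{4/\varepsilon}}\lesssim c_0.\tag{12}$$

**Step 3: construction of $w$.** Take $c_0$ small. For $|w|\le\frac14$, the inverse $G_w=(D+w-PVP)^{-1}$ exists on mean-zero functions by a Neumann series. As maps $E'\to E$,
$$\|G_w\|\lesssim1,\qquad\|G_w-D^{-1}\|\lesssim A+|w|.$$
The map $w\mapsto\langle V1\rangle+\langle VG_wPV1\rangle$ has size $O(A)$ and derivative $O(A^2)$ on this disc. Let $w$ be its unique fixed point, and put $\varphi=G_wPV1$. Then
$$(D+w-V)(1+\varphi)=0,\qquad\langle\varphi\rangle=0,\qquad|w|+\|\varphi\|_E\lesssim A.$$
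For fixed $\xi,\kappa$ we have $\rho\sim1+k^2+|\eta|$, and $V$ is of first order in $x$. Bootstrapping shows that $\varphi$ is smooth. So $\chi=e^\Phi(1+\varphi)$ is a smooth solution of $(D-U+w)\chi=0$.

If $U$ is replaced by $\lambda U$, these objects are holomorphic for $|\lambda|<1$. Near $\lambda=0$, normalize $\langle\chi\rangle=1$. Then $w=\lambda\langle U\chi\rangle$ and
$$\chi=1+\lambda D^{-1}U+\lambda^2D^{-1}P(UD^{-1}U)+O(\lambda^3).$$
Thus $w(\lambda U)=\lambda^2w_2+\lambda^3w_3+O(\lambda^4)$.

**Step 4: conservation.** Along a smooth solution, $w$ and $\varphi\in E$ are $C^1$ in $t$ by the implicit function theorem. Applying $\partial_t+\mathcal M$ to the eigenvalue equation for $\chi=e^\Phi(1+\varphi)$ gives
$$(D+w-V)F=-\dot w(1+\varphi),\qquad F=e^{-\Phi}(\chi_t+\mathcal M\chi)\in E.$$
Subtract a multiple of $1+\varphi$ from $F$ so that $\langle F\rangle=0$. Applying $P$ gives $F=-\dot wG_w\varphi$, so $\|F\|_E\lesssim A|\dot w|$. Taking means gives $|\dot w|=|\langle VF\rangle|\lesssim A^2|\dot w|$. Hence $\dot w=0$.

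**Step 5: integration in $\xi$.** Integrating by parts in the equation for $w$ gives
$$w=\langle h^2\rangle+\big\langle(U_h-2h_x+h^2)\,G_wP(U_h+h^2)\big\rangle.$$
Let $\|F\|_*=\|(\rho(\zeta)^{-1/2}+\rho(-\zeta)^{-1/2})\hat F\|_{\ell^2}$, and put $e_1=\|U_h\|_*+\|h_x\|_*$ and $e_2=\|h^2\|_*$. By disjointness of spectra, $\langle h_xD^{-1}U_h\rangle=0$. Therefore
$$\big|w-\langle h^2\rangle-\langle U_hD^{-1}U_h\rangle\big|\lesssim W:=Ae_1^2+e_1e_2+e_2^2.\tag{13}$$
Replacing $U$ by $\lambda U$, $|\lambda|\le1$, multiplies $W$ by at most $|\lambda|^3$. In particular, the two quadratic terms in (13) sum to $w_2$.

We show that $\int W\,d\xi\lesssim1$. On $\Gamma$ we have $\rho(\pm\zeta)\gtrsim|k|(1+|\nu-\xi|)$. With (10), this gives
$$e_1^2\lesssim\sum_\zeta\frac{|\hat U(\zeta)|^2}{(\kappa+|k|)(1+|\nu-\xi|)},\qquad\text{so}\qquad\|e_1\|_{L^r}\lesssim_r\mathfrak m\quad(r>2).$$

For $e_2$, let $1/r_0=1/2+\varepsilon/3$. Young's inequality bounds $\hat h*\hat h$ in $\ell^{3/(2\varepsilon)}$ by $\|\hat h\|_{\ell^{r_0}}^2$. For each fixed $r>2$, the $\ell^r$ norm of $\rho^{-1/2}\mathbf 1_{|k|\le\kappa}$ is $O(\kappa^{1/2})$. Also $\sum_{0<|k|\le\kappa/2}\sum_\eta|g|^{-3}\lesssim1$ by (10). Two applications of Hölder's inequality give
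$$e_2\lesssim\kappa^{1/2}\|\hat h\|_{\ell^{r_0}}^2\lesssim\kappa^{1/2}\sum_\zeta|g|^{2\varepsilon-2}|\hat U_l|^2.$$
Since $\|U_l\|_2^2\lesssim\kappa\mathfrak m^2$, Minkowski's inequality yields
$$\|e_2\|_{L^r}\lesssim\kappa^{2\varepsilon+1/r-1/2}\mathfrak m^2\qquad(r\ge1).$$

Apply Hölder's inequality to the three terms of $W$. Use $A\in L^{4/\varepsilon}$ in the first, $e_2\in L^{r_0}$ in the second, and $e_2\in L^2$ in the third. Each factor $e_1$ then has an exponent greater than $2$. As $\mathfrak m\le2c_0\kappa^{-\delta}$, we obtain $\int W\,d\xi\lesssim1$.

Finally, let $0<|U|_\kappa\le c_0\kappa^{1/4}$. Write $U=\lambda U_*$, where $|U_*|_\kappa=2c_0\kappa^{1/4+\delta}$ and $0<\lambda\le\frac12$. By (13), the holomorphic function $z\mapsto(w-w_2)(zU_*)$ is $O(W(\xi;U_*))$ on the unit disc. Cauchy's estimates give
$$|w-w_2-w_3|(U)\lesssim\lambda^4W(\xi;U_*).$$
Integrating in $\xi$ proves (9). ∎

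## 5. The global bound

Let $U$ be smooth and real, and set $\alpha_j(\kappa)=\pi^{-1}\int\operatorname{Re}w_j\,d\xi$ for $j=2,3$. These integrals converge absolutely and can be computed termwise.

**The quadratic term.** We have $\pi^{-1}\int\operatorname{Re}(1/p)\,d\xi=\operatorname{sgn}(k+\kappa)/k$. Pairing $\zeta$ with $-\zeta$ gives
$$\alpha_2(\kappa)=\sum_{|k|>\kappa}\frac{|\hat U(\zeta)|^2}{|k|}.$$
For an integer $K\ge4$, summing over half-integers $\kappa>K$ produces the modified mass
$$F_K(U):=\sum_\zeta\min\Big(1,\frac K{|k|}\Big)|\hat U(\zeta)|^2=\|U\|_2^2-\sum_{\kappa>K}\alpha_2(\kappa).\tag{14}$$

**The cubic term.** For $\zeta_1+\zeta_2+\zeta_3=0$, partial fractions give
$$\frac1\pi\int\frac{d\xi}{p(\zeta_1)p(-\zeta_3)}=-\frac{\operatorname{sgn}(\kappa+k_1)-\operatorname{sgn}(\kappa-k_3)}{k_1k_2k_3(1+i\vartheta/\sqrt3)},\qquad\vartheta=\frac{k_1\eta_3-k_3\eta_1}{k_1k_2k_3}.$$
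The quantity $\vartheta$ is invariant under cyclic permutations and changes sign under transpositions. Moreover $k_1k_2k_3(3+\vartheta^2)=-\Omega(\zeta_1,\zeta_2)$. Averaging over permutations gives
$$\alpha_3(\kappa)=2\sum_{\zeta_1+\zeta_2+\zeta_3=0}\frac{\sum_j\operatorname{sgn}(k_j)\mathbf 1_{|k_j|>\kappa}}{\Omega(\zeta_1,\zeta_2)}\,\hat U(\zeta_1)\hat U(\zeta_2)\hat U(\zeta_3).$$
Since $\sum k_j=0$, summing the numerator over $\kappa>K$ gives
$$\sum_j\operatorname{sgn}(k_j)(|k_j|-K)_+=-\sum_j\operatorname{sgn}(k_j)\min(|k_j|,K).$$
This is $O(K)$, and it vanishes unless some $|k_j|>K$. By Lemma 2(1) and (4), a block with $N\gtrsim K$ contributes
$$\lesssim\frac{K\Delta}{nQ}N^{3\sigma}|U|_K^3\sim KN^{3\sigma-3/2}\Theta^{-3/2}|U|_K^3.$$
There are $O(\log N)$ blocks for each $N,\Theta$. Since $\sigma<\frac14$,
$$\Big|\sum_{\kappa>K}\alpha_3(\kappa)\Big|\lesssim K^{3\sigma-1/2}(\log K)|U|_K^3\lesssim K^{2\sigma-1/4}|U|_K^3.\tag{15}$$

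**Proof of (b) for smooth solutions.** Let $K_0\ge4$ be dyadic. Suppose that on a time interval containing $0$,
$$|U(t)|_{K_0}\le H\le c_0K_0^{1/4}.$$
Since $|U|_\kappa$ decreases in $\kappa$, Proposition 7 applies for every $\kappa>K_0$. It shows that $\alpha_2(\kappa)+\alpha_3(\kappa)$ varies by $O(\kappa^{-1-4\delta}H^4)$ on this interval. Sum over $\kappa>K$, and use (14), (15) and conservation of $\|U\|_2$. For all integers $K\ge K_0$ we get
$$|F_K(U(t))-F_K(U(0))|\lesssim K^{2\sigma-1/4}H^3+K^{-4\delta}H^4.$$
Because $0<2\sigma<1$,
$$\sum_{K\ge K_0\text{ dyadic}}K^{-2\sigma}F_K(U)\sim|U|_{K_0}^2.$$
As $2\sigma+4\delta=\frac12$, there is $C_2\ge1$ such that
$$|U(t)|_{K_0}^2\le C_2\big(\|U(0)\|_{H^{s,0}}^2+K_0^{-1/4}H^3+K_0^{-1/2}H^4\big).$$

Take $H^2=4C_2\|U(0)\|_{H^{s,0}}^2$, and take $K_0\sim C_3(1+H)^4$ with $C_3$ large. Then $H\le c_0K_0^{1/4}$, and the right side above is at most $H^2/2$. By continuity, $|U(t)|_{K_0}\le H$ for all $t\in\mathbb R$. Hence
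$$\|U(t)\|_{H^{s,0}}\lesssim K_0^\sigma H\lesssim H(1+H)^{4\sigma},$$
which is (b).

**End of the proof of the Theorem.** By the bound just proved, smooth solutions starting in a fixed ball of $H^{s,0}$ stay in a fixed larger ball for all time. Proposition 6 can therefore be iterated with a uniform time step. On any $[-T,T]$, finitely many iterations give a Lipschitz, real-analytic extension of the smooth flow on the original ball. By density, the extension is unique and satisfies (b). ∎
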